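\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem*{Thm*}{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Exa}[Lem]{Example}

\newcommand{\C}{\mathcal C}
\newcommand{\E}{\mathcal E}
\renewcommand{\L}{\mathcal L}
\renewcommand{\O}{\mathcal O}
\newcommand{\CC}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fX}{\mathfrak X}
\newcommand{\Mb}{\overline{\mathcal M}_{g,n+1}}
\newcommand{\Jb}{\overline{\mathcal J}}
\newcommand{\col}{\colon}
\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\Pic}{Pic}

\title[Minimal models of the universal Jacobian]{The minimal models of the universal Jacobian via tropical geometry and applications}
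\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\to\Mb$ be a proper representable morphism, birational over $\Mb$ to the universal Jacobian. Assume that $X$ has canonical singularities and relatively nef canonical class. We prove that $X$ is a moduli space of torsion-free rank-$1$ sheaves. No projectivity, flatness, group action or toroidal structure is assumed. Thus the compactified universal Jacobians are exactly the minimal models of the universal Jacobian. The proof shows that $X$ is locally a toric variety, whose cone is swept out by a tropical Abel map. For models which are schemes, we obtain a similar result for families of reduced curves with planar singularities. As an application, we describe the Abel maps with values in an arbitrary minimal model.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History and motivation}
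To extend the Abel map to singular curves one needs a target, and the standard targets are moduli spaces of torsion-free rank-$1$ sheaves. They were constructed for nodal curves by Oda and Seshadri \cite{OS}, for families of integral curves by Altman and Kleiman \cite{AK}, and for families of reduced curves by Simpson \cite{Si} and Esteves \cite{Es}. Universal versions are due to Caporaso \cite{Ca}, Melo \cite{Me}, and Kass and Pagani \cite{KP}.

Abreu and Pacini \cite{AP} resolved the universal Abel map with values in Esteves' space, by a toric blowup of $\Mb$ described through flows on graphs. Such blowups underlie the formula for the logarithmic double ramification cycle in \cite{HMPPS}. They depend on the target, so one would like to know all the possible targets.

Pagani and Tommasi \cite{PT} found proper moduli spaces of sheaves which do not come from a polarization. Recently Fava, Pagani and Viviani \cite{FPV} classified all the modular compactifications of the universal Jacobian. In these works the boundary points are sheaves by definition. This leaves a more basic question. Are torsion-free sheaves only a convenient way to compactify, or does the geometry of the Jacobian force them?

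Birational geometry gives the question a precise form. The Jacobian is a family of varieties with trivial canonical class, and the distinguished compactifications of such a family are its relative minimal models. In view of \cite{PT}, we should allow models which are proper but not projective. In general these are hard to control, since the cone of divisors does not see them. For instance, a general quintic threefold is its own unique projective minimal model, yet flopping any one of its lines gives another minimal model, which is not a scheme.

In this paper we show that every minimal model of the universal Jacobian is a moduli space of sheaves.

\subsection{The results}
We work over $\CC$, and we fix $g\ge1$ and $n\ge0$. Twisting by the first marked point identifies the universal Jacobians of all degrees, so we work in degree $0$. A \emph{model} is a normal stack $X$, proper and representable over $\Mb$, with a birational map over $\Mb$ from the universal Jacobian. It is \emph{minimal} if it has canonical singularities and $K_X$ is relatively nef. It is \emph{small} if it is isomorphic in codimension one to the space of invertible sheaves of multidegree zero.

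Let $\fM$ be the stack of torsion-free rank-$1$ sheaves of degree $0$, with the usual normalization at the separating nodes (see Section \ref{sec:sheaves}). A \emph{compactified Jacobian} is a nonempty open substack of $\fM$ with a relative good moduli space which is proper over the base.

\begin{Thm*}[\ref{thm:main}]
For a model $X$ of the universal Jacobian over $\Mb$, the following are equivalent:
\begin{enumerate}
\item $X$ is minimal;
\item $X$ is small;
\item $X$ is the good moduli space of a compactified Jacobian $\fX$.
\end{enumerate}
In this case $\fX$ is unique: it is the domain of definition of the rational map $\fM\dra X$.
\end{Thm*}

Hence the classification of \cite{FPV} is a classification of all minimal models. It follows that every minimal model is flat over $\Mb$ and has toric singularities, and that the smooth ones are exactly the fine compactified Jacobians (Corollary \ref{cor:smooth}).

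The main step is Theorem \ref{thm:chart}, which determines the local structure of a small model. The vector fields of a torus uniformizing the degenerating Jacobians are regular in codimension one, hence everywhere. This forces the model to be locally toric. The possible cones are very few, and each of them also occurs in a moduli space of semistable sheaves.

For models which are schemes, we can allow worse singularities and families which are not versal.

\begin{Thm*}[\ref{thm:schemes}]
Let $\C\to S$ be a pointed family of connected reduced curves with planar singularities, with $\C$ and $S$ smooth. Assume that, outside codimension two in $S$, the components of a fiber meet only at separating nodes, and that the geometric generic Jacobian has Picard number one. Then every small model which is a scheme is the good moduli space of a unique compactified Jacobian. It is projective over $S$ if and only if it is given by a polarization.
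\end{Thm*}

Finally, in Corollary \ref{cor:abel} we find the domain of definition of an Abel map with values in any minimal model. We also show that the blowups of \cite{AP} give its local resolution for every smooth minimal model.

Section \ref{sec:prelim} contains preliminaries on sheaves and models. In Section \ref{sec:recognize} we give a criterion for a model to be a compactified Jacobian and we treat the case of schemes. Section \ref{sec:cones} is devoted to the local structure of small models, and Section \ref{sec:main} to the main theorem. Applications and open problems are in Section \ref{sec:app}, and related works are discussed in Section \ref{sec:comparison}.

\section{Compactified Jacobians and models}\label{sec:prelim}

\subsection{Families of curves}
We call an open subset \emph{big} if its complement has codimension at least two.

\begin{Def}
A \emph{regular family} is a flat projective morphism $\pi\col\C\to S$ with a section $p_0$, such that:
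\begin{enumerate}
\item $S$ is a smooth irreducible quasi-projective variety and $\C$ is smooth;
\item the fibers are connected reduced curves of arithmetic genus $g\ge 1$ with planar singularities;
\item over a big open subset $S_1\subset S$, distinct components of a fiber meet only at separating nodes.
\end{enumerate}
The family is \emph{versal stable} if it is the pullback of the universal curve by an \'etale map $S\to\Mb$. In this case we take for $S_1$ the locus of curves with at most one node.
\end{Def}

Fix a regular family. Its generic fiber $\C_\eta$ is smooth, and $p_0$ lies in the smooth locus of $\pi$. We let $P\to S$ be the group space of invertible sheaves of degree $0$ on every component. It is smooth with connected fibers.

A \emph{tail} of a fiber $C$ is a subcurve $T$ which does not contain $p_0$ and meets its complement $T^c$ at a single point, a node. The local equation of $\C$ there is $xy=t$, where $t$ is a coordinate on $S$. Hence, \'etale locally on $S$, the tail $T$ is a fiber of a Cartier divisor $\mathcal T\subset\C$ lying over $t=0$. Tails specialize to tails, so these divisors account for all the tails of the nearby fibers. The degree of $\O(\mathcal T)$ is $-1$ on $T$ and $0$ on the other tails of $C$. Thus, for every invertible sheaf $\L$ on $\C$, the sheaf
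\begin{equation}\label{eq:twist}
\L^\circ:=\L\Big(\sum_T\deg(\L|_T)\,\mathcal T\Big)
\end{equation}
has degree $0$ on every tail. The twisting divisor is canonical, so $\L^\circ$ is defined over all of $S$.

\subsection{Sheaves and polarizations}\label{sec:sheaves}
Let $I$ be a torsion-free rank-$1$ sheaf on a fiber and let $Y$ be a subcurve. We denote by $I_Y$ the restriction of $I$ to $Y$ modulo torsion. We set $\deg I_Y:=\chi(I_Y)-\chi(\O_Y)$, and we let $\delta_Y$ be the length of $Y\cap Y^c$.

Let $\fM\to S$ be the stack of torsion-free rank-$1$ sheaves of degree $0$ which are invertible at the separating nodes and have degree $0$ on every tail. It is open in the stack of coherent sheaves, so it is algebraic, locally of finite type, and has affine diagonal.

\begin{Prop}\label{prop:M}
The stack $\fM$ is normal, irreducible and flat over $S$, and the invertible sheaves are dense in every fiber.

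If $\pi$ is versal stable, then $\fM$ is smooth. More precisely, let $t_e$ be the coordinate on $S$ smoothing a node $e$. On a versal deformation space of a sheaf $I$ we have $t_e=x_ey_e$ if $I$ is not invertible at $e$. The functions $x_e,y_e$ and the remaining $t_e$ are part of a system of coordinates, and $x_e=y_e=0$ is the locus of sheaves which are not invertible at $e$.
\end{Prop}

\begin{proof}
For $k\gg0$, a sheaf $I$ embeds in $\O(k)$ and $\mathrm{Ext}^1(I,\O(k))=0$. So $\fM$ has a smooth cover by open subsets of relative Hilbert schemes of points. Since the singularities are planar, these are flat local complete intersections over $S$, and the subschemes supported at smooth points are dense in their fibers; see \cite{AIK} and \cite[Section 2]{MRV}. Hence $\fM$ is Cohen--Macaulay and smooth in codimension one, so it is normal. It is irreducible because it is flat with irreducible generic fiber. For the second statement, see \cite[Section 3]{CKV}.
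\end{proof}

A \emph{polarization} is a class $\mu\in\Pic(\C)_\Q$ of degree $0$ on every fiber and on every tail. We write $\mu(Y)$ for its degree on $Y$. A sheaf $I$ of degree $0$ is \emph{$\mu$-semistable} if
\begin{equation}\label{eq:ss}
\deg I_Y-\mu(Y)+\frac{\delta_Y}{2}\ge0
\end{equation}
for every subcurve $Y$. Applying \eqref{eq:ss} to the tails and their complements, we see that these sheaves form an open substack $\fM_\mu\subset\fM$. Over $S_1$, both $\mu$ and the sheaves in $\fM$ have degree $0$ on every component. So every sheaf of $\fM|_{S_1}$ is $\mu$-stable.

We need some notation for theta classes. Let $F\in\Pic(\C_\eta)_\Q$ have degree $g-1$. Choose a class $\xi\in K(\C_\eta)$ of rank $k>0$ and determinant $kF$. We let $\Theta_F\in\Pic(P_\eta)_\Q$ be $-1/k$ times the determinant of cohomology of the product of $\xi$ with a Poincar\'e sheaf. If $F$ is an invertible sheaf, this is the class of the theta divisor $\{I\,;\,h^0(I\otimes F)>0\}$. The map $F\mapsto\Theta_F$ is affine, and its linear part is the autoduality of $P_\eta$. Hence every class in $\Pic(P_\eta)_\Q$ which is numerically equivalent to a theta divisor has the form $\Theta_F$.

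\begin{Prop}\label{prop:Simpson}
The stack $\fM_\mu$ has a good moduli space $q_\mu\col\fM_\mu\to\Jb_\mu$, projective over $S$. The closed points of the fibers of $q_\mu$ are the polystable sheaves, and $q_\mu$ is a $\mathbb G_m$-gerbe over the stable locus. There is a relatively ample $\Q$-Cartier class on $\Jb_\mu$ which restricts to $\Theta_F$ on $P_\eta$, where $F=\frac12\omega_\pi-\mu$.
\end{Prop}

\begin{proof}
Inequality \eqref{eq:ss} can be written as $\chi(I_Y)+\deg(F|_Y)\ge0$. Choose an invertible sheaf $B$ such that $H:=F-B$ is relatively ample. Then $I$ is $\mu$-semistable if and only if $I':=I\otimes B$ is semistable with respect to $H$ in the sense of Simpson. So the first statements follow from \cite[Theorem 1.21]{Si}.

Let $\O(1)$ be a multiple of $H$, and let $h$ be the Hilbert polynomial of $I'$. For $l\gg m\gg0$, the construction gives a relatively ample class with fibers
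\[
\det H^0(I'(l))^{\otimes h(m)}\otimes\det H^0(I'(m))^{\otimes -h(l)};
\]
see \cite[Sections 4.3 and 8.1]{HL}. The class $B\otimes(h(l)[\O(m)]-h(m)[\O(l)])$ has positive rank, and its determinant divided by its rank is $B+H=F$.
\end{proof}

\subsection{Small and minimal models}

\begin{Def}
A \emph{model} is a normal irreducible algebraic space $X$, proper over $S$, with a birational $S$-map $P\dra X$. It is \emph{small} if this map restricts to an isomorphism between big open subsets. It is \emph{minimal} if $X$ has canonical singularities and $K_X$ has nonnegative degree on every curve in a fiber of $X\to S$.

A \emph{compactified Jacobian} is a nonempty open substack $\fX\subset\fM$ with a good moduli space $\fX\to X$, in the sense of \cite{Alp}, such that $X$ is proper over $S$. It is \emph{fine} if all its sheaves are simple.
\end{Def}

Over $\Mb$, these conditions are imposed on \'etale charts.

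\begin{Lem}\label{lem:small}
If $\fX\to X$ is a compactified Jacobian, then $\fX\supset\fM|_{S_1}$, the fibers of $X\to S$ have dimension $g$, and $X$ is a small model.
\end{Lem}

\begin{proof}
The space $X$ is normal and irreducible by \cite[Theorem 4.16]{Alp}. Over $S_1$, the stack $\fM$ is a gerbe over $\Jb_0$. So $X|_{S_1}$ is open in $\Jb_0|_{S_1}$, and it is equal to it by properness. In particular it contains $P|_{S_1}$ as a big open subset. By Proposition \ref{prop:M}, every fiber of $X\to S$ is dominated by an open subset of the Picard scheme of the corresponding curve. Hence it has dimension $g$, and $X|_{S_1}$ is big in $X$.
\end{proof}

Esteves' space parametrizes the $\mu$-semistable sheaves for which \eqref{eq:ss} is strict whenever $Y$ is a proper subcurve containing $p_0$. It is a fine compactified Jacobian by \cite{Es}. For a versal stable family it is smooth, by Proposition \ref{prop:M}. So the next result applies to such families.

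\begin{Prop}\label{prop:minimal}
Assume that $\pi$ has a smooth small model $\Jb$. Then a model $X$ is minimal if and only if it is small. In this case $K_X$ is the pullback of a Cartier divisor on $S$ and $X$ is terminal. In particular $X$ has rational singularities and is smooth in codimension two.
\end{Prop}

\begin{proof}
The canonical sheaf of the group space $P$ is a pullback from $S$, so the same holds for every small model. Assume that $X$ is small. Locally on $S$, one differential form generates both $\omega_X$ and $\omega_{\Jb}$, so $X$ and $\Jb$ have the same discrepancies. They also have the same exceptional divisors. Hence $X$ is terminal and minimal. For the last sentence of the statement, see \cite[Corollary 5.18 and Theorem 5.22]{KM}.

Now assume that $X$ is minimal. Take a common resolution $p\col Y\to X$, $q\col Y\to\Jb$ and write
\[
K_Y=p^*K_X+A=q^*K_{\Jb}+B.
\]
Here $A$ is effective and $p$-exceptional, while $B$ is effective and its support is the union of all the $q$-exceptional divisors. The divisor $B-A$ is $q$-nef and $A-B$ is $p$-nef. The negativity lemma \cite[Lemma 3.39]{KM} holds for algebraic spaces, by \'etale localization and Chow's lemma, and it gives $A=B$. Hence every prime divisor of $X$ appears on $\Jb$.

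Conversely, let $D$ be a prime divisor of $\Jb$. If $D$ does not dominate $S$, then it is the only prime divisor of $\Jb$ over some prime divisor of $S$. The space $X$ also has a prime divisor over the latter, which must be $D$. If $D$ dominates $S$, we use that a rational map from a variety with rational singularities to an abelian variety is a morphism (see \cite[Lemma 2.4.1]{BS}). So $X_\eta\to P_\eta$ is a proper birational morphism, and $D$ appears on $X$.
\end{proof}

\section{Recognizing a compactified Jacobian}\label{sec:recognize}

Throughout this section $\pi$ is a regular family.

\subsection{Gluing}
We first show that an affine open subset of a compactified Jacobian determines the sheaves it parametrizes. We will use that the complement of a dense affine open subset of a separated Noetherian scheme has pure codimension one.

\begin{Lem}\label{lem:affine}
Let $q\col\fX\to X$ be a compactified Jacobian, $U\subset X$ a nonempty affine open subscheme, and $\fU:=q^{-1}(U)$. Then the inclusion $\fU\to\fM$ is an affine morphism, and $\fU$ is the domain of definition of the rational map $\fM\dra U$.
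\end{Lem}

\begin{proof}
Let $V\to\fM$ be a smooth morphism from an affine scheme, and let $V'\subset V$ be the preimage of $\fU$. The map $V'\to\fU$ is affine, because $\fM$ has affine diagonal. Taking global sections of quasi-coherent sheaves is exact on $\fU$, because $U$ is affine. So it is exact on $V'$, and $V'$ is affine by Serre's criterion. This proves the first statement. It also shows that $\fM\setminus\fU$ has pure codimension one.

Suppose that $\fU\to U$ extends to a larger open substack $\fU'$. Then $\fU'\setminus\fU$ contains a point $\zeta$ of codimension one. By flatness $\zeta$ lies over $S_1$, so $\zeta\in\fX$. Since $X$ is separated, the extension agrees with $q$ on $\fU'\cap\fX$. Hence $q(\zeta)\in U$, a contradiction.
\end{proof}

\begin{Def}
An open subset $U$ of a model $X$ is \emph{classical} if, for some polarization $\mu$, the birational map $X\dra\Jb_\mu$ restricts to an open immersion on $U$.
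\end{Def}

\begin{Prop}\label{prop:glue}
Let $X$ be a model which, \'etale locally on $S$, is covered by classical open subsets. Let $\fX$ be the domain of definition of $\fM\dra X$. Then $f\col\fX\to X$ is a good moduli space, and $\fX$ is the only compactified Jacobian giving the model $X$.
\end{Prop}

\begin{proof}
Domains of definition commute with \'etale base change, and being a good moduli space is \'etale local on the target. So we can assume that $X$ is covered by affine classical open subsets $U\subset\Jb_\mu$, with $\mu$ depending on $U$. The substack $f^{-1}(U)$ is the domain of definition of $\fM\dra U$. By Lemma \ref{lem:affine} it equals $q_\mu^{-1}(U)$. Hence $f$ is a good moduli space over each $U$.

By the same lemma, the preimage of $U$ in any compactified Jacobian with model $X$ is $f^{-1}(U)$. This proves uniqueness.
\end{proof}

\subsection{Models which are schemes}
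In this subsection we assume that the geometric generic fiber of $P$ has Picard number one. This holds, for instance, for versal stable families.

\begin{Lem}\label{lem:ample}
Let $D$ be an effective divisor on $P$ which meets $P_\eta$. Then there is a polarization $\mu$ such that the birational transform $D_\mu$ of $D$ on $\Jb_\mu$ is $\Q$-Cartier and ample over $S$.
\end{Lem}

\begin{proof}
By the hypothesis on the Picard number, the class of $D_\eta$ is $c\,\Theta_F$ for some $F$ and some $c\in\Q_{>0}$. Since $\C$ is smooth, the class $\frac12\omega_{\C_\eta}-F$ extends to $\C$. By \eqref{eq:twist}, it extends to a polarization $\mu$. By Proposition \ref{prop:Simpson}, $D_\mu$ is $\Q$-linearly equivalent to the sum of a relatively ample class and a vertical $\Q$-divisor. Now $\Jb_\mu$ is small, and $P\to S$ is smooth with connected fibers. So every vertical divisor on $\Jb_\mu$ is a pullback from $S$, and the result follows.
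\end{proof}

\begin{Thm}\label{thm:schemes}
Let $\pi$ be a regular family whose geometric generic Jacobian has Picard number one. Let $X$ be a small model which is a scheme. Then $X$ is the good moduli space of a unique compactified Jacobian. Moreover, $X$ is projective over $S$ if and only if $X=\Jb_\mu$ for some polarization $\mu$.
\end{Thm}

\begin{proof}
For the first statement we can assume that $S$ is affine. Let $U\subset X$ be a nonempty affine open subset. Its complement is a divisor $D$, and $D$ meets the generic fiber because $g\ge1$. Choose $\mu$ as in Lemma \ref{lem:ample}. Then $U$ and $\Jb_\mu\setminus D_\mu$ are normal affine varieties with the same function field and the same prime divisors, so they are equal. Thus $U$ is classical, and Proposition \ref{prop:glue} applies.

If $X$ is projective over $S$, apply Lemma \ref{lem:ample} to an effective ample divisor $D$ on $X$. The relative section algebras of $D$ and $D_\mu$ coincide. Taking $\mathrm{Proj}$, we get $X=\Jb_\mu$.
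\end{proof}

\section{The cones $\sigma_{\E,\phi}$ and the local structure of a small model}\label{sec:cones}

An algebraic space need not be covered by affine open subschemes, so the previous argument does not apply to it. We replace it by a local analysis.

From now on $\pi$ is versal stable. We fix a point $0\in S$, with fiber $C$ and dual graph $\Gamma$. We let $E$ be the set of edges of $\Gamma$, and we orient each edge $e$ from a vertex $e^-$ to a vertex $e^+$. Passing to an \'etale neighborhood of $0$, we assume that:
\begin{itemize}
\item there are coordinates $(t_e)_{e\in E},r_1,\dots,r_m$ centered at $0$, and the node $e$ persists exactly over $t_e=0$;
\item every node of a fiber is a deformation of a node of $C$;
\item for every vertex $v$ there is a section $p_v$ through a smooth point of the corresponding component.
\end{itemize}
Let $\Delta\subset S$ be a small polydisc around $0$, and let $\Delta^*\subset\Delta$ be the locus where no $t_e$ vanishes.

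\subsection{Uniformization and the tropical Abel map}
Let $c_e$ be the class of the vanishing cycle of $e$ in the first homology of a nearby smooth fiber. It is zero if $e$ is separating, and primitive otherwise. For $\E\subset E$, the classes $(c_e)_{e\in\E}$ are linearly independent if and only if removing $\E$ does not disconnect $\Gamma$.

The $c_e$ span an isotropic sublattice. We choose a primitive Lagrangian sublattice $L\cong\Z^g$ containing it, and we set $\TT:=L\otimes\CC^*$. For $c\in L$ and $t\in\CC^*$ we write $t^c:=c\otimes t\in\TT$. The following description is classical.

\begin{Prop}\label{prop:unif}
There is a surjective, locally biholomorphic homomorphism $\varepsilon\col\TT\times\Delta\to P|_\Delta$ with the following properties, for a suitable choice of the signs of the $c_e$.
\begin{enumerate}
\item Over $\Delta^*$, the map $\varepsilon$ is a Galois covering with group $L^\vee$. An element $\lambda\in L^\vee$ acts as multiplication by
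\[
q_\lambda=h_\lambda\prod_{e\in E}t_e^{\lambda(c_e)c_e},
\]
where $h_\lambda\col\Delta\to\TT$ is holomorphic.
\item Over $\Delta^*$, the Abel section $\O(p_{e^+}-p_{e^-})$ equals $\varepsilon(h_e\,t_e^{c_e})$, where $h_e\col\Delta\to\TT$ is holomorphic.
\end{enumerate}
\end{Prop}

\begin{proof}
The monodromy fixes $L$. The differentials $\omega_1,\dots,\omega_g$ normalized with respect to a basis of $L$ form a frame of $\pi_*\omega_\pi$ over $\Delta$. So the exponential map of $P$ induces $\varepsilon$. The residue of $\omega_i$ at the node $e$ is $\frac1{2\pi\sqrt{-1}}\int_{c_e}\omega_i$. Hence the integral of $\omega_i$ along a path is holomorphic on $\Delta$, except for a term $\pm\frac{\log t_e}{2\pi\sqrt{-1}}\int_{c_e}\omega_i$ for each crossing of the neck $e$; see \cite[Chapter III]{Fay} and \cite{Na}. Closed paths give (1). A path from $p_{e^-}$ to $p_{e^+}$ crossing only the neck $e$ gives (2).
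\end{proof}

We set $N:=L\oplus\Z^E$. Each $u\in N^\vee$ defines a monomial function $\chi^u$ on $\TT\times\Delta^*$. For $e\in E$ and $k\in\Z$ we set
\[
\rho_{e,k}:=(kc_e,e)\in N.
\]

\begin{Def}
Let $\E\subset E$ be a set of edges, none of which is separating, and let $\phi\in\Z^E$. We let $\sigma_{\E,\phi}\subset N_\R$ be the cone generated by the vectors $\rho_{e,\phi(e)}$ for $e\in E$ and $\rho_{e,\phi(e)+1}$ for $e\in\E$.
\end{Def}

Note that $\E$ may disconnect $\Gamma$. The points of $\sigma_{\E,\phi}$ are the pairs
\[
\Big(\sum_{e\in E}\phi(e)\ell_ec_e+\sum_{e\in\E}x_ec_e,\ \ell\Big),\qquad \ell\in\R^E_{\ge0},\quad 0\le x_e\le\ell_e.
\]
The first entry is the image under the tropical Abel map of a divisor with one moving point on each edge of $\E$, on the tropical curve with edge lengths $\ell$.

For a cone $\sigma$ generated by finitely many $\rho_{e,k}$, the affine toric variety $U_\sigma$ maps to $\CC^E$. We set $V_\sigma:=U_\sigma\times_{\CC^E}\Delta$. It is a normal complex space containing $\TT\times\Delta^*$.

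\begin{Def}
Let $X$ be a model and let $x\in X$ be a point over $0$. A \emph{toric chart of type $(\sigma,y)$} at $x$ is an isomorphism of analytic germs $(V_\sigma,y)\to(X,x)$ which generically agrees with $\varepsilon$, where $y$ lies over $0$ and in the closed orbit of $U_\sigma$.
\end{Def}

\subsection{Existence of toric charts}

\begin{Thm}\label{thm:chart}
Let $X$ be a small model. Then every point $x\in X$ over $0$ has a toric chart whose cone is $\sigma_{\E,\phi}$, for some $\E$ and $\phi$.
\end{Thm}

\begin{proof}
Let $W$ be a small connected analytic neighborhood of $x$. We call \emph{branches} the irreducible components of the divisor $\prod t_e=0$ in $W$. We can assume that they all contain $x$. Let $W^\circ\subset W$ be the big open subset which is identified with an open subset of $P$. Let $W^*$ be the part of $W^\circ$ lying over $\Delta^*$. It is connected, because $W$ is normal.

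\smallskip
\emph{Step 1. The inclusion $W^*\to P$ lifts to $\TT\times\Delta^*$.}

The covering $\varepsilon$ defines a class $\kappa\in H^1(P|_{\Delta^*},L^\vee)$. Let $\Jb$ be a smooth small model. The general point of each boundary divisor of $\Jb|_\Delta$ lies in $P$, and $\varepsilon$ has a local section at such a point. So $\kappa$ vanishes on the small loops around the boundary divisors, and it extends to $\Jb|_\Delta$.

Pull $\kappa$ back to a resolution $p\col Y\to X$ which dominates $\Jb$ and is an isomorphism over $W^*$. By the exponential sequence, $R^1p_*\Z$ injects into $R^1p_*\O_Y$. The latter vanishes by Proposition \ref{prop:minimal}. Hence, after shrinking $W$, the class $\kappa$ vanishes on $p^{-1}(W)$, and so on $W^*$. We obtain an open embedding
\[
(z,t,r)\col W^*\to\TT\times\Delta^*.
\]

\smallskip
\emph{Step 2. The invariant vector fields extend to $W$.}

For $\nu\in N$, let $\partial_\nu$ be the vector field on $W^*$ such that $\partial_\nu\chi^u=u(\nu)\chi^u$ and $\partial_\nu r_j=0$. The fields $\partial_\nu$ and $\partial/\partial r_j$ commute, and they span the tangent spaces of $W^*$.

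Let $b$ be a branch. A general point of $b$ lies in $W^\circ$, and exactly one $t_e$ vanishes there. Near this point, $z$ differs from a local section of $\varepsilon$ by some $q_\lambda$. Set
\[
k:=\lambda(c_e),\qquad \rho_b:=\rho_{e,k},\qquad z':=z\,t_e^{-kc_e}.
\]
By Proposition \ref{prop:unif}, $(z',t,r)$ is a local isomorphism onto an open subset of $\TT\times\Delta$. Therefore $\chi^u$ is meromorphic along $b$, of order $u(\rho_b)$. Moreover, every $\partial_\nu$ is a constant linear combination of the fields $z_i'\,\partial/\partial z_i'$ and $t_f\,\partial/\partial t_f$, and $\partial_{\rho_b}=t_e\,\partial/\partial t_e$ in these coordinates.

Let $\sigma$ be the cone generated by the $\rho_b$. Since $W$ is normal, we deduce the following facts.
\begin{enumerate}
\item[(a)] Each $\chi^u$ is meromorphic on $W$. It is holomorphic at $x$ if and only if $u\in\sigma^\vee$. In that case it is nonzero at $x$ if and only if $u\in\sigma^\perp$.
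\item[(b)] The fields $\partial_\nu$ and $\partial/\partial r_j$ extend to derivations of $\O_W$.
\item[(c)] The field $\partial_{\rho_b}$ vanishes along $b$. Hence $\partial_\nu$ vanishes at $x$ for every $\nu$ in the lattice $N_\sigma:=N\cap\mathrm{span}(\sigma)$.
\end{enumerate}
By (a), the embedding of Step 1 extends to a holomorphic map $\psi\col W\to V_\sigma$, and $y:=\psi(x)$ lies in the closed orbit.

\smallskip
\emph{Step 3. The map $\psi$ is an isomorphism at $x$.}

Choose a splitting $N=N_\sigma\oplus N'$, so that $N^\vee=N_\sigma^\vee\oplus N'^\vee$. By (a), the monomials in $N'^\vee$ are units. Take logarithms of the monomials of a basis of $N'^\vee$, and subtract their values at $x$. Let $w_1,\dots,w_d$ be these functions together with the $r_j$.

By (b), there are commuting holomorphic vector fields $\xi_1,\dots,\xi_d$ on $W$ with $\xi_iw_j=\delta_{ij}$. They are the $\partial_\nu$, for $\nu$ in the dual basis of $N'$, and the $\partial/\partial r_j$. Their flows give an isomorphism
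\[
(W,x)\cong(W_0,x)\times(\CC^d,0),\qquad W_0:=\{w_1=\dots=w_d=0\}.
\]
We identify $A:=\O_{W_0,x}$ with the subring of $\O_{W,x}$ killed by the $\xi_i$.

For $\nu\in N_\sigma$, the field $\partial_\nu$ commutes with the $\xi_i$ and vanishes at $x$. So its flow is defined on the germ $(W,x)$ for every time, and it preserves $A$. The flow at time $2\pi\sqrt{-1}$ fixes all the $\chi^u$ and $r_j$. These functions separate the points of $W^*$, so this flow is the identity. Thus the compact torus $K:=N_\sigma\otimes S^1$ acts on $(W_0,x)$.

Let $\mathfrak m$ be the maximal ideal of $A$. Averaging over $K$, we can lift a basis of eigenvectors of $\mathfrak m/\mathfrak m^2$ to eigenfunctions generating $\mathfrak m$. Let $f$ be one of them, of weight $u\in N_\sigma^\vee$. The function $f/\chi^u$ on $W^*$ is killed by the $\xi_i$ and by all the $\partial_\nu$ with $\nu\in N_\sigma$. Hence it is a nonzero constant, and $u\in\sigma^\vee$ by (a).

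We conclude that the maximal ideal of $\O_{W,x}$ is generated by the $w_i$ and by monomials in $\sigma^\vee$. So $\psi^*\col\O_{V_\sigma,y}\to\O_{W,x}$ is surjective. Both rings are domains of the same dimension, so $\psi^*$ is an isomorphism.

\smallskip
\emph{Step 4. The shape of $\sigma$.}

Every $t_e$ vanishes at $x$, so for every $e$ some $\rho_b$ has the form $\rho_{e,k}$. If $e$ is separating, this vector does not depend on $k$. Otherwise, let $k\le k'$ be the least and the greatest index which occur. Then $\rho_{e,k}$ and $\rho_{e,k'}$ generate the face of $\sigma$ on which the coordinates $\ell_f$, for $f\ne e$, vanish. If $k'\ge k+2$, this face gives a singularity of type $A_{k'-k-1}$ along a subspace of codimension two through $x$. This contradicts Proposition \ref{prop:minimal}. Hence $k'\le k+1$, and $\sigma=\sigma_{\E,\phi}$ for some $\E$ and $\phi$.
\end{proof}

\begin{Exa}
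Let $\Gamma$ consist of two vertices joined by two edges $e,f$. Then $c_e=\pm c_f$. If $|\E|\le1$, the cone $\sigma_{\E,\phi}$ is smooth. If $\E=\{e,f\}$, it is the cone over a square, and $V_\sigma$ has a transversal threefold node. By Theorem \ref{thm:chart}, no other singularity can occur on a minimal model over such a curve.
\end{Exa}

\section{The modularity of minimal models}\label{sec:main}

We keep the notation of Section \ref{sec:cones}. By Lemma \ref{lem:small}, Theorem \ref{thm:chart} applies to $\Jb_\mu$. We begin by identifying the set $\E$ in this case.

\begin{Lem}\label{lem:E}
Let $I$ be a $\mu$-polystable sheaf on $C$, and let $\sigma_{\E,\phi}$ be the cone of a toric chart of $\Jb_\mu$ at $x=q_\mu(I)$. Then $\E$ is the set of nodes at which $I$ is not invertible.
\end{Lem}

\begin{proof}
Fix an edge $e$. Let $S_e\subset S_1$ be the locus where $t_e$ vanishes and no other $t_f$ does. Let $Z_e$ be the set of points over $S_e$ at which $\Jb_\mu\to S$ is not smooth.

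In the chart, the points over $S_e$ lie in the toric variety of the face of $\sigma_{\E,\phi}$ lying over the ray $e$. If $e\notin\E$, this face is a ray and the map to $\Delta$ is smooth. If $e\in\E$, the face is two-dimensional and $t_e$ is a product of two coordinates. The map then fails to be smooth along the orbit of the face, whose closure contains $x$. So $e\in\E$ if and only if $x\in\overline{Z_e}$.

Let $\mathfrak Z_e\subset\fM_\mu$ be the closed substack of sheaves which are not invertible at $e$. By Proposition \ref{prop:M}, it is the closure of its part over $S_e$, and this part is $q_\mu^{-1}(Z_e)$. Good moduli space morphisms are closed, so $\overline{Z_e}=q_\mu(\mathfrak Z_e)$. The sheaf $I$ is the unique closed point of $q_\mu^{-1}(x)$. Hence $x\in q_\mu(\mathfrak Z_e)$ if and only if $I\in\mathfrak Z_e$.
\end{proof}

Next we use translations by Abel sections to show that every chart occurs in some $\Jb_\mu$.

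\begin{Prop}\label{prop:realize}
Let $\sigma=\sigma_{\E,\phi}$, and let $y\in V_\sigma$ be a point over $0$ in the closed orbit. Then there is a polarization $\mu$ such that $\Jb_\mu$ has a toric chart of type $(\sigma,y)$.
\end{Prop}

\begin{proof}
Both ends of a nonseparating edge lie on the same side of every separating edge. Hence
\[
\mu:=\frac12\sum_{e\in\E}(p_{e^+}-p_{e^-})
\]
is a polarization. On the partial normalization of $C$ at $\E$, choose an invertible sheaf of degree $-\#\{e\in\E\,;\,e^-=v\}$ on each component $v$. Let $I$ be its pushforward to $C$, which has degree $0$. For every subcurve $Y$ we have
\[
\deg I_Y-\mu(Y)+\frac{\delta_Y}2=\frac12\,\#\{e\in Y\cap Y^c\,;\,e\notin\E\}.
\]
This number is nonnegative, and it vanishes only if $I=I_Y\oplus I_{Y^c}$. So $I$ is $\mu$-polystable. By Theorem \ref{thm:chart} and Lemma \ref{lem:E}, $\Jb_\mu$ has a toric chart with cone $\sigma_{\E,\phi'}$, for some $\phi'$.

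Set $k_e:=\phi(e)-\phi'(e)$ if $e$ is nonseparating, and $k_e:=0$ otherwise. Tensoring by
\[
\L:=\O\Big(\sum_e k_e(p_{e^+}-p_{e^-})\Big)
\]
gives an isomorphism $\Jb_\mu\to\Jb_{\mu+\L}$. By Proposition \ref{prop:unif}, it lifts to the multiplication by $\prod_e(h_et_e^{c_e})^{k_e}$ on $\TT\times\Delta^*$. The monomial part of this factor induces the automorphism of $N$ taking $\rho_{e,j}$ to $\rho_{e,j+k_e}$. The remaining part is a holomorphic map $\Delta\to\TT$. So the multiplication extends to an isomorphism $V_{\sigma_{\E,\phi'}}\to V_\sigma$. Replacing $\mu$ by $\mu+\L$, we get a chart of type $(\sigma,y')$, for some $y'$.

Finally, $L$ surjects onto $N/N_\sigma$, because $N_\sigma$ contains a vector $\rho_{e,k}$ for every $e$. Hence $y=\tau y'$ for some $\tau\in\TT$. The holomorphic section $\varepsilon(\tau)$ of $P$ acts on $\Jb_\mu|_\Delta$ by tensor product. It carries our chart to a chart of type $(\sigma,y)$.
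\end{proof}

We can now prove the main result.

\begin{Thm}\label{thm:main}
For a model $X$ of the universal Jacobian over $\Mb$, or over a variety \'etale over it, the following are equivalent:
\begin{enumerate}
\item $X$ is minimal;
\item $X$ is small;
\item $X$ is the good moduli space of a compactified Jacobian $\fX$.
\end{enumerate}
In this case $\fX$ is the domain of definition of $\fM\dra X$. Moreover, \'etale locally on the base, $X$ is a scheme covered by classical open subsets.
\end{Thm}

\begin{proof}
Conditions (1) and (2) are equivalent by Proposition \ref{prop:minimal}, and (3) implies (2) by Lemma \ref{lem:small}.

Assume (2). Fix a point $0$ of the base, and pass to an \'etale neighborhood $S$ as in Section \ref{sec:cones}. Let $x\in X$ be a point over $0$. By Theorem \ref{thm:chart}, there is a toric chart at $x$ of some type $(\sigma_{\E,\phi},y)$. By Proposition \ref{prop:realize}, some $\Jb_\mu$ has a chart of the same type. Both charts generically agree with $\varepsilon$. Hence the birational map $X\dra\Jb_\mu$ extends to a biholomorphism from an analytic neighborhood $W$ of $x$ onto an open subset of $\Jb_\mu$.

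Let $G\subset X\times_S\Jb_\mu$ be the closure of the graph of the birational map. The Zariski closure and the analytic closure agree, so the proper map $G\to X$ is an isomorphism over $W$. It is therefore an isomorphism over a Zariski neighborhood of $x$. Thus $X\dra\Jb_\mu$ is defined and \'etale near $x$. A separated \'etale birational morphism between integral spaces is an open immersion, so $x$ has a classical neighborhood.

Since $X$ is proper over $S$, these neighborhoods cover $X$ after shrinking $S$ around $0$. The point $0$ was arbitrary, so Proposition \ref{prop:glue} applies over every \'etale chart of $\Mb$. The domain of definition of $\fM\dra X$ is defined globally, and the theorem follows.
\end{proof}

\section{Applications and further problems}\label{sec:app}

In this section $X$ is a minimal model for a versal stable family, and $\fX\to X$ is the corresponding compactified Jacobian.

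\subsection{Smooth minimal models}

\begin{Cor}\label{cor:smooth}
The model $X$ is flat over $S$ and has Gorenstein terminal toric singularities. Moreover, the following are equivalent:
\begin{enumerate}
\item $X$ is smooth;
\item the analytic local rings of $X$ are $\Q$-factorial;
\item $\fX$ is fine.
\end{enumerate}
\end{Cor}

\begin{proof}
The singularities are described by Proposition \ref{prop:minimal} and Theorem \ref{thm:chart}. In particular $X$ is Cohen--Macaulay. Its fibers have dimension $g$ by Lemma \ref{lem:small}, so it is flat over $S$.

Clearly (1) implies (2). If $\fX$ is fine, it is a gerbe over $X$, so (3) implies (1) by Proposition \ref{prop:M}.

Assume (2). Let $x\in X$, let $U\subset\Jb_\mu$ be a classical neighborhood of $x$, and let $I$ be the polystable sheaf over $x$. The cone $\sigma_{\E,\phi}$ of a chart at $x$ is simplicial. All its given generators are extremal, so the classes $(c_e)_{e\in\E}$ are linearly independent. Hence $\E$ does not disconnect $\Gamma$. By Lemma \ref{lem:E} the sheaf $I$ is simple. It is then $\mu$-stable, so it is the only sheaf over $x$.
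\end{proof}

In particular, a smooth proper model whose canonical bundle is trivial on the fibers is an open subspace of the Altman--Kleiman space of simple sheaves.

\subsection{Abel maps}
An invertible sheaf $\L$ of relative degree $0$ on $\C$ defines an Abel map $\alpha_\L\col S\dra X$. The universal Abel maps correspond to the sheaves $\omega_\pi^k(\sum a_ip_i)$, where the $p_i$ are the marked points. Recall the twist $\L^\circ$ defined in \eqref{eq:twist}.

\begin{Cor}\label{cor:abel}
The map $\alpha_\L$ is defined at $s\in S$ if and only if the restriction of $\L^\circ$ to the fiber over $s$ lies in $\fX$.

Assume moreover that $X$ is smooth. Then, over the completion of $S$ at $s$, the normalization of the closure of the image of $\alpha_\L$ is covered by open subsets of the toric blowups $T_{\L,\mu}$ of \cite[Section 6.2]{AP}, for finitely many polarizations $\mu$.
\end{Cor}

\begin{proof}
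The sheaf $\L^\circ$ defines a section $a\col S\to\fM$, and $\alpha_\L$ is defined on $a^{-1}(\fX)$. Conversely, assume that $\alpha_\L$ is defined at $s$. Passing to an affine \'etale neighborhood, we can assume that it is a morphism from $S$ to an affine open subset $U\subset X$. Let $\fU\subset\fX$ be the preimage of $U$. Then $a^{-1}(\fU)$ is affine by Lemma \ref{lem:affine}, and it contains the big open subset $S_1$. So it equals $S$.

If $X$ is smooth, the proof of Corollary \ref{cor:smooth} shows that it is covered, near the fiber over $s$, by open subsets of the stable loci of finitely many $\Jb_\mu$. Each stable locus is open in the corresponding space of Esteves. By \cite[Section 6.2]{AP}, the normalization of the closure of the image of the Abel map in that space is $T_{\L,\mu}$. Closure and normalization commute with restriction to open subsets, and we are done.
\end{proof}

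\subsection{Further problems}
For curves with arbitrary planar singularities, Theorem \ref{thm:schemes} only covers models which are schemes. We do not know whether it holds for all algebraic spaces, because Theorem \ref{thm:chart} uses the torus attached to the nodes. We have not treated nonreduced fibers. The proof of Theorem \ref{thm:chart} integrates vector fields, so the case of positive characteristic also remains open.

\section{Comparison with previous works}\label{sec:comparison}

The toric description of compactified Jacobians goes back to Mumford \cite{Mu}, Oda and Seshadri \cite{OS}, Namikawa \cite{Na} and Alexeev \cite{Ale}. Their local rings were computed by Casalaina-Martin, Kass and Viviani \cite{CKV}. The cones $\sigma_{\E,\phi}$ are the cones over the cells of \cite{OS}, with variable edge lengths. When $\E$ is nondisconnecting, they are the cones attached to pseudo-divisors in \cite{AP}. These works describe spaces obtained by a given construction. Theorem \ref{thm:chart} shows that the same local structure is forced on a space which is known only in codimension one.

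The closest results are two recent classifications. Fava, Pagani and Viviani \cite{FPV} classify the compactifications of the universal Jacobian which are moduli spaces of sheaves. Feusi and Molcho \cite{FM} give a birational classification of orbifold compactifications which are logarithmically smooth and carry an action of the Jacobian. Their setting includes nonminimal models and arbitrary logarithmically smooth bases. For minimal models over $\Mb$, the modularity assumed in \cite{FPV}, and the toric structure and group action assumed in \cite{FM}, are consequences of Theorems \ref{thm:chart} and \ref{thm:main}.

The projective case of Theorem \ref{thm:schemes} is the least surprising part of this paper. It follows the principle of Hu and Keel \cite{HK} that small projective modifications come from variation of stability. For moduli spaces of sheaves on K3 surfaces, the analogous statement is due to Bayer and Macr\`i \cite{BM}. The relative Picard groups and the projectivity of modular compactifications of the universal Jacobian are studied by Viviani \cite{Vi}.

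The idea of describing a nonprojective quotient by affine pieces, each with its own linearization, is familiar from the theory of good quotients; see Hausen \cite{Ha}. Section \ref{sec:recognize} adapts it to the stack of sheaves. The use of logarithmic vector fields to recognize toric singularities is close in spirit to the work of Bergner \cite{Be} on log canonical pairs with locally free logarithmic tangent sheaf.

\end{document}
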